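\documentclass[12pt, twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Movable curves and subvarieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\coeff}{\operatorname{coeff}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\OO}{\mathcal{O}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
We bound from below the log canonical degree of movable curves, uniformly over the varieties mapping to a fixed pair. We deduce the geometric Lang--Vojta conjecture, in a quantitative form, for every pair satisfying the numerical condition of Ru and Vojta. This covers the complement of any $2n$ properly intersecting ample divisors in a variety of dimension $n\geq 2$, and all sufficiently ramified projective covers of such a variety.
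\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

One aim of birational geometry is to read the positivity of the canonical divisor from curves. Gongyo and Lehmann \cite{GL} proved that the existence of good minimal models is equivalent to the following assertion: a kawamata log terminal pair is of log general type as soon as its log canonical divisor has positive degree on every movable curve. Good minimal models have recently been constructed in all dimensions in \cite{OAI1} and \cite{OAI2}. For a single variety, the failure of general type is therefore always witnessed by movable curves.

The next question concerns all subvarieties of a given variety at once. The expected answer is the geometric form of the conjectures of Lang and Vojta:

\begin{conj}\label{lang}
Let $U$ be a quasi-projective variety of log general type. Then there is a proper closed subset $Z\subset U$ such that every closed subvariety of positive dimension not contained in $Z$ is of log general type.
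\end{conj}

We prove Conjecture \ref{lang} for a class of varieties defined by a numerical condition on the boundary. The condition is expressed through the following invariant.

\begin{defi}\label{beta}
Let $X$ be a projective variety, $L$ a big $\mathbb{R}$-Cartier divisor and $D$ a non-zero effective Cartier divisor. Set
$$\beta(L,D)=\frac{1}{\vol(L)}\int_0^{\infty}\vol(L-tD)\,dt.$$
\end{defi}

Effective Cartier divisors are said to \emph{intersect properly} if, at each point, the local equations of those passing through the point form a regular sequence. Our main theorem gives a lower bound for the log canonical degree of a movable curve on a subvariety, with a constant that does not depend on the subvariety.

\begin{thm}[=Corollary \ref{logcor}]\label{thmA}
Let $X$ be a complex projective variety with an ample divisor $H$. Let $D_1,\dots,D_q$ be non-zero effective Cartier divisors that intersect properly, and put $D=\sum D_j$. Suppose that
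\begin{equation}\label{RV}
\sum_{j=1}^q\beta(L,D_j)D_j-L\quad\text{is big}
\end{equation}
for some big $\mathbb{Q}$-Cartier divisor $L$. Then there are a constant $c>0$ and a proper closed subset $Z\supset\Supp D$ of $X$ with the following property. If $W\not\subset Z$ is a subvariety of dimension $d\geq1$, and $f:Y\to W$ is a resolution such that $G=(f^*D)_{\mathrm{red}}$ has simple normal crossings, then
$$K_Y+G-c\,f^*H\quad\text{is pseudo-effective.}$$
In particular $W\setminus D$ is of log general type, and $\vol(K_Y+G)\geq c^d\,(H^d.W)$.
\end{thm}

Condition \eqref{RV} holds whenever there are enough ample components.

\begin{thm}[=Corollary \ref{amplecor}]\label{thmB}
Let $X$ be a complex projective variety of dimension $n\geq2$ and let $D_1,\dots,D_q$ be ample effective Cartier divisors.
\begin{itemize}
\item[(1)] If $q\geq 2n$ and the $D_j$ intersect properly, then the conclusion of Theorem \ref{thmA} holds. Thus Conjecture \ref{lang} is true for $X\setminus D$.
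\item[(2)] If $q>2n^2$ and no point lies on more than $n$ of the $D_j$, then the same conclusion holds with $Z=\Supp D$.
\end{itemize}
\end{thm}

Since the constant $c$ is uniform, the coefficients of the boundary can be lowered slightly. We obtain a statement for kawamata log terminal pairs (Theorem \ref{main}), and from it projective cases of the conjecture.

\begin{thm}[=Corollary \ref{covercor}]\label{thmC}
Under the hypotheses of Theorem \ref{thmA} there is an integer $m_0$ with the following property. Let $\pi:X'\to X$ be a finite surjective morphism of varieties such that $\pi^*D_j=m_jD_j'$, with $D_j'$ an effective Cartier divisor and $m_j\geq m_0$ for all $j$. Then every subvariety of $X'$ of positive dimension not contained in $\pi^{-1}(Z)$ is of general type.
\end{thm}

We also show that a map to such a pair, with image not in $Z$, factors through the reduction map of the source studied in \cite{GL} (Corollary \ref{reductioncor}).

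Condition \eqref{RV} comes from Diophantine approximation. Building on work of Corvaja--Zannier \cite{CZ}, Levin \cite{Lev} and Autissier \cite{Aut}, Ru and Vojta \cite{RV} proved inequalities which, under \eqref{RV}, force integral points and entire curves in $X\setminus D$ to be degenerate. The numbers $2n$ and $2n^2$ in Theorem \ref{thmB} are those of \cite{Aut} and \cite{Lev}. The case of algebraic curves, including the passage to large multiplicities, is treated by Rousseau, Turchet and Wang \cite{RTW}. What is new here is the case $\dim W\geq2$. It is not a formal consequence of the case of curves: the genus of a movable curve on $W$ can be far larger than its canonical degree, so a lower bound for the former does not bound the latter.

Conjecture \ref{lang} is known for subvarieties of semiabelian varieties (see \cite{Abr} and the references there), for varieties with suitably large linear representations of the fundamental group \cite{CDY}, and for complements of general hypersurfaces of high degree (cf.\ \cite{BD}). Our hypotheses involve neither the fundamental group nor genericity. For example, suppose in Theorem \ref{thmB} that $X$ is smooth with $H^1(X,\OO_X)=0$, and that the $D_j$ are the components of a simple normal crossing divisor and are numerically independent. Then $X\setminus D$ has no non-constant map to a semiabelian variety.

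The proof combines the Wronskian argument, which goes back to Pl\"ucker and Cartan, with three tools due to others. These are the positivity theorem of Campana and P\u{a}un \cite{CP}, the filtration lemma of Autissier \cite{Aut}, and the slopes of multi-filtered vector spaces of Faltings and W\"ustholz \cite{FW}. The last of these produces an exceptional set independent of $W$, as in Vojta's refinement of the subspace theorem \cite{Voj}. The principle that a jet differential with values in an anti-big line bundle forces general type is due to Campana and P\u{a}un. Related estimates for determinants of jets appear in the recent work on non-vanishing \cite{OAI2} and on Calabi--Yau varieties \cite{Xu}.

These results are partial. We do not prove Conjecture \ref{lang} in general, and we make no progress on the main problem still open in the minimal model program, the termination of arbitrary sequences of flips.

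Section \ref{sec2} collects the facts we need on slopes, filtrations and the invariant $\beta$. In Section \ref{sec3} we prove the Wronskian inequality for a linear system on a smooth variety. Section \ref{sec4} turns it into a subspace theorem for varieties of any dimension and deduces the theorems above.

\section{Preliminaries}\label{sec2}

\begin{conv}
The ground field is $\mathbb{C}$. Varieties are irreducible and reduced, but need not be normal. For $\mathbb{R}$-divisors $A,B$ on a smooth projective variety we write $A\succeq B$ if $A-B$ is pseudo-effective.
\end{conv}

\subsection{Log pairs and slopes}

A \emph{log smooth pair} $(Y,\Gamma)$ consists of a smooth projective variety $Y$ of positive dimension and a $\mathbb{Q}$-divisor $\Gamma$ with simple normal crossing support and coefficients in $[0,1]$.

\begin{defi}
Let $Y$ be a smooth projective variety. A class $\gamma\in N_1(Y)_{\mathbb{R}}$ is \emph{movable} if $E.\gamma\geq0$ for every effective divisor $E$. For a locally free sheaf $\mathcal{E}$, we denote by $\mu^{\max}_\gamma(\mathcal{E})$ the supremum of $c_1(\mathcal{F}).\gamma/\rk\mathcal{F}$ over the non-zero coherent subsheaves $\mathcal{F}\subset\mathcal{E}$.
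\end{defi}

By duality, a divisor is pseudo-effective if and only if its degree on every movable class is non-negative. By \cite{BDPP}, the movable classes form the closed cone spanned by the movable curves.

\begin{thm}[{\cite[Sections 2 and 4]{GKP}}]\label{tensor}
Let $\gamma$ be a movable class and let $\mathcal{E},\mathcal{E}'$ be non-zero locally free sheaves. Then $\mu^{\max}_\gamma(\mathcal{E})$ is finite, and
$$\mu^{\max}_\gamma(\mathcal{E}\otimes\mathcal{E}')=\mu^{\max}_\gamma(\mathcal{E})+\mu^{\max}_\gamma(\mathcal{E}').$$
\end{thm}

Let $(Y,\Gamma)$ be a log smooth pair and let $\rho:\widetilde{Y}\to Y$ be a Kawamata cover adapted to $\Gamma$. It is a finite morphism from a smooth variety. The orbifold cotangent bundle $\rho^*\Omega^1(Y,\Gamma)$ of \cite{CP} is a locally free sheaf of rank $\dim Y$ on $\widetilde{Y}$. It contains $\rho^*\Omega_Y^1(\log\lfloor\Gamma\rfloor)$, and its first Chern class is $\rho^*(K_Y+\Gamma)$.

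\begin{thm}[{\cite[Theorem 1.3]{CP}}]\label{campanapaun}
If $K_Y+\Gamma$ is pseudo-effective, then $c_1(\mathcal{Q}).\rho^*\gamma\geq0$ for every torsion-free quotient $\mathcal{Q}$ of $\rho^*\Omega^1(Y,\Gamma)$ and every movable class $\gamma$ on $Y$.
\end{thm}

\begin{lem}\label{slopebound}
Let $(Y,\Gamma)$ be a log smooth pair and $G\leq\lfloor\Gamma\rfloor$ a reduced divisor. Let $M$ be a nef $\mathbb{R}$-divisor such that $K_Y+\Gamma+M$ is pseudo-effective. Then every movable class $\gamma$ satisfies
$$\mu^{\max}_\gamma(\Omega^1_Y(\log G))\leq(K_Y+\Gamma+M).\gamma.$$
\end{lem}

\begin{proof}
Suppose first that $M=0$, and let $\mathcal{F}\subset\Omega^1_Y(\log G)$ be a non-zero subsheaf. As $\rho$ is flat, $\rho^*\mathcal{F}$ is a subsheaf of $\rho^*\Omega^1(Y,\Gamma)$. The torsion of the quotient has effective first Chern class, and Theorem \ref{campanapaun} applies to the quotient modulo torsion. Hence $c_1(\mathcal{F}).\gamma\leq(K_Y+\Gamma).\gamma$. The right side is non-negative, so the inequality survives when we divide the left side by $\rk\mathcal{F}$.

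In general, take a $\mathbb{Q}$-divisor $A$ such that $A-M$ is ample. Then $A$ is ample. For $l$ large and divisible and $B\in|lA|$ general, the pair $(Y,\Gamma+\frac1lB)$ is log smooth and its log canonical divisor is pseudo-effective. The first case gives the bound $(K_Y+\Gamma+A).\gamma$. Now let the class of $A$ tend to that of $M$.
\end{proof}

\subsection{Filtered vector spaces}

\begin{defi}
An \emph{order function} on a finite-dimensional vector space $V$ is a map $o:V\to\mathbb{R}_{\geq0}\cup\{\infty\}$, infinite exactly at $0$, such that $\{o\geq x\}$ is a subspace for every $x$. Its \emph{weight} is
$$w(o;V)=\int_0^\infty\dim\{o\geq x\}\,dx.$$
\end{defi}

Every basis $s_1,\dots,s_N$ of $V$ satisfies $\sum o(s_i)\leq w(o;V)$. Equality holds if the basis is \emph{adapted} to $o$, meaning that each $\{o\geq x\}$ is spanned by part of it. Any two order functions have a common adapted basis. It follows that, for order functions $o,o_1,o_2$,
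\begin{equation}\label{superadd}
o\geq o_1+o_2\quad\Longrightarrow\quad w(o;V)\geq w(o_1;V)+w(o_2;V).
\end{equation}
An order function restricts to a subspace $V'$. It induces one on $V/V'$, whose value at a class is the maximum over its representatives. Then $w(o;V)=w(o;V')+w(o;V/V')$.

The next lemma is a form of the Harder--Narasimhan argument of \cite{FW}.

\begin{lem}\label{finitelymany}
Let $\{o_u\}_{u\in U}$ be a finite family of integer-valued order functions on $V\neq0$. There is a finite set $\mathcal{V}$ of non-zero subspaces of $V$ with the following property. For any real numbers $p_u\geq0$, there is $V'\in\mathcal{V}$ such that every non-zero quotient $Q$ of $V'$ satisfies
$$\frac{1}{\dim Q}\sum_u p_u\,w(o_u;Q)\geq\frac{1}{\dim V}\sum_u p_u\,w(o_u;V).$$
\end{lem}

\begin{proof}
To a non-zero subspace $V'$ attach the vector $(\dim V',(w(o_u;V'))_{u\in U})$. Its entries are bounded integers, so only finitely many vectors occur. Let $\mathcal{V}$ contain one subspace for each of them.

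Given the $p_u$, call the left side of the inequality the slope of $Q$. Some $V'\in\mathcal{V}$ has the largest slope among all non-zero subspaces of $V$. Its slope is at least that of $V$. If $Q=V'/V''$, then $V''$ is zero or has slope at most that of $V'$. By additivity of weights, the slope of $Q$ is at least that of $V'$.
\end{proof}

\subsection{The invariant $\beta$}

\begin{lem}\label{finitelevel}
Let $X$ be a projective variety, $L$ a big $\mathbb{Q}$-Cartier divisor, and $D_1,\dots,D_q$ non-zero effective Cartier divisors. Given $\epsilon>0$, there is $m\geq1$ such that $mL$ is Cartier, $h^0(mL)>0$, and for all $j$
$$\sum_{k\geq1}h^0(mL-kD_j)\geq(\beta(L,D_j)-\epsilon)\,m\,h^0(mL).$$
\end{lem}

\begin{proof}
The function $t\mapsto\vol(L-tD_j)$ is continuous and vanishes for large $t$. So there is an integer $l\geq1$ such that, for all $j$,
$$\frac1l\sum_{i\geq1}\vol\bigl(L-\tfrac ilD_j\bigr)>(\beta(L,D_j)-\epsilon)\vol(L).$$
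Since $h^0(mL-kD_j)$ is non-increasing in $k$, for $m$ divisible by $l$ we have
$$\sum_{k\geq1}h^0(mL-kD_j)\geq\frac ml\sum_{i\geq1}h^0\bigl(m(L-\tfrac ilD_j)\bigr).$$
The volume of a $\mathbb{Q}$-divisor is a limit along sufficiently divisible $m$ by \cite[Example 11.4.7]{Laz}. Hence every large and sufficiently divisible $m$ has the required property.
\end{proof}

The choice of $L$ in the next lemma is the one used in \cite{Lev} and \cite{Aut}.

\begin{lem}\label{equidegree}
Let $X$ be a projective variety of dimension $d\geq1$ and let $D_1,\dots,D_q$ be ample effective Cartier divisors. There are real numbers $a_j>0$ such that $L=\sum a_jD_j$ satisfies
$$\beta(L,D_j)\geq\frac{q}{2d}\,a_j\quad\text{for all }j.$$
The inequalities are strict if $d\geq2$.
\end{lem}

\begin{proof}
Consider $(\sum a_jD_j)^d$ on the set where all $a_j>0$ and $\prod a_j=1$. It is at least $a_j^dD_j^d$ for each $j$, so it attains a minimum. At a minimum the numbers $a_jD_j.L^{d-1}$ are all equal, hence equal to $L^d/q$. Siu's inequality \cite[Theorem 2.2.15]{Laz} gives
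$$\vol(L-tD_j)\geq L^d-d\,t\,L^{d-1}.D_j=L^d\Bigl(1-\frac{d\,t}{qa_j}\Bigr).$$
Integrating over $0\leq t\leq qa_j/d$ proves the bound. For small $t>0$ we have $\vol(L-tD_j)=(L-tD_j)^d$. If $d\geq2$, then $L^{d-2}.D_j^2>0$, so the displayed inequality is strict for such $t$.
\end{proof}

\section{Wronskians and movable classes}\label{sec3}

On a curve, the Pl\"ucker formula bounds the total vanishing of a linear system at finitely many points in terms of the degree and the genus. In this section we prove a version for a movable class on a variety of any dimension. The genus is replaced by the maximal slope of the logarithmic cotangent bundle.

Let $Y$ be a smooth projective variety, $\mathcal{L}$ a line bundle and $Q\subset H^0(Y,\mathcal{L})$ a non-zero subspace. Each prime divisor $F$ defines an order function $\ord_F$ on $Q$, and each point $y$ defines an order function $\mult_y$. We write $w(Q)$ for the value of $w(\mult_y;Q)$ at a general point $y$.

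\begin{prop}\label{wronskian}
Let $G$ be a reduced simple normal crossing divisor on $Y$ and put $r=\dim Q$. Then $w(Q)\leq r(r-1)/2$, and every movable class $\gamma$ satisfies
$$\sum_{F\subset G}w(\ord_F;Q)\,F.\gamma\ \leq\ r\,\mathcal{L}.\gamma+w(Q)\,\mu^{\max}_\gamma(\Omega^1_Y(\log G)),$$
where $F$ runs through the components of $G$.
\end{prop}

\begin{proof}
Choose local coordinates in which $G$ is a union of coordinate hyperplanes. Put $\theta_i=x_i\partial/\partial x_i$ if $\{x_i=0\}$ belongs to $G$, and $\theta_i=\partial/\partial x_i$ otherwise. Let $\mathcal{D}_k$ be the sheaf of differential operators $\mathcal{L}\to\OO_Y$ which, in a local trivialization of $\mathcal{L}$, have the form $\sum_{|\alpha|\leq k}g_\alpha\theta^\alpha$ with $g_\alpha$ regular. It is independent of the choices and is a left $\OO_Y$-module. With $\mathcal{D}_{-1}=0$, the symbol gives
$$\mathcal{D}_k/\mathcal{D}_{k-1}\cong\Sym^kT_Y(-\log G)\otimes\mathcal{L}^{-1}.$$
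Applying operators to the members of $Q$ defines an $\OO_Y$-linear map $\mathcal{D}_k\to Q^*\otimes\OO_Y$. Let $\mathcal{I}_k$ be its image, and set $\mathcal{G}_k=\mathcal{I}_k/\mathcal{I}_{k-1}$ and $r_k=\rk\mathcal{G}_k$.

We first compute the ranks. At a point $y\notin G$, the image of the fiber of $\mathcal{D}_k$ in $Q^*$ is the annihilator of $\{s\in Q\mid\mult_ys>k\}$. Hence $\rk\mathcal{I}_k=r$ for large $k$, and
$$\sum_kr_k=r,\qquad\sum_kk\,r_k=w(Q).$$
Let $l$ be the least integer with $\rk\mathcal{I}_l=r$. Locally $\mathcal{I}_k$ is generated by $\mathcal{I}_{k-1}$ and the derivatives $\theta_i\mathcal{I}_{k-1}$, for $k\geq1$. If $r_k=0$, the generic fiber of $\mathcal{I}_{k-1}$ is therefore stable under the $\theta_i$, and all later $r_{k'}$ vanish as well. So $r_0,\dots,r_l$ are all positive. It follows that $w(Q)\leq0+1+\dots+(r-1)$.

Next we bound $c_1(\mathcal{I}_l)$ from below. Put $\mu=\mu^{\max}_\gamma(\Omega^1_Y(\log G))$. Since $\mathcal{G}_k$ is a quotient of $T_Y(-\log G)^{\otimes k}\otimes\mathcal{L}^{-1}$, its dual is a subsheaf of rank $r_k$ of $\Omega^1_Y(\log G)^{\otimes k}\otimes\mathcal{L}$. The torsion of $\mathcal{G}_k$ has effective first Chern class. By Theorem \ref{tensor},
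$$-c_1(\mathcal{G}_k).\gamma\leq c_1(\mathcal{G}_k^*).\gamma\leq r_k\,(k\mu+\mathcal{L}.\gamma).$$
Summing over $0\leq k\leq l$ gives
\begin{equation}\label{lower}
-c_1(\mathcal{I}_l).\gamma\leq r\,\mathcal{L}.\gamma+w(Q)\,\mu.
\end{equation}

Finally we bound $c_1(\mathcal{I}_l)$ from above. The sheaf $\mathcal{T}=(Q^*\otimes\OO_Y)/\mathcal{I}_l$ is torsion. Thus $-c_1(\mathcal{I}_l)$ is the class of the effective divisor whose coefficient along a prime divisor is the length of $\mathcal{T}$ at its generic point. Fix a component $F$ of $G$ with local equation $x$. Choose a basis $s_1,\dots,s_r$ of $Q$ adapted to $\ord_F$, and put $e_i=\ord_Fs_i$. Each $\theta_j$ preserves the powers of the ideal $(x)$. So at the generic point of $F$ we have
$$\mathcal{I}_l\subset\bigoplus_{i=1}^r x^{e_i}\OO_Y\cdot s_i^*,$$
and the length of $\mathcal{T}$ there is at least $\sum e_i=w(\ord_F;Q)$. As $\gamma$ is movable,
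$$\sum_{F\subset G}w(\ord_F;Q)\,F.\gamma\leq-c_1(\mathcal{I}_l).\gamma.$$
Together with \eqref{lower} this proves the proposition.
\end{proof}

\begin{rem}
The inequality cannot be improved. Take $Y=\mathbb{P}^1$, let $G$ consist of $q$ points, and let $Q=H^0(\OO(a))$. Both sides are then equal to $q\,a(a+1)/2$ for $\gamma=[Y]$.
\end{rem}

We record the asymptotic form of Proposition \ref{wronskian}, although it is not needed later. For a big divisor $L$ on $Y$, let $\beta_{\mathrm{gen}}(L)$ be the invariant $\beta$ of the pull-back of $L$ and the exceptional divisor on the blow-up of a very general point.

\begin{cor}\label{pluecker}
Let $(Y,G)$ be a log smooth pair with $G$ reduced and $K_Y+G$ pseudo-effective. For every big $\mathbb{Q}$-divisor $L$,
$$L+\beta_{\mathrm{gen}}(L)\,(K_Y+G)\ \succeq\ \sum_{F\subset G}\beta(L,F)\,F.$$
\end{cor}

\begin{proof}
Apply Proposition \ref{wronskian} and Lemma \ref{slopebound} to $Q=H^0(Y,mL)$, and divide by $m\dim Q$. By \cite[Sections 2 and 3]{BJ}, the normalized weights of any divisorial valuation converge to its invariant $\beta$ as $m\to\infty$.
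\end{proof}

\section{Applications to subvarieties}\label{sec4}

We now fix a target $X$ and let $Y$ vary. A linear system on $X$ can lose dimension when it is pulled back to $Y$, and the pull-back of $D$ can be arbitrarily tangent or non-reduced. We first show that neither effect harms the estimate, provided the image of $Y$ is not contained in one fixed closed set. We then prove the theorems of the introduction.

\subsection{A subspace theorem for varieties of any dimension}

\begin{setup}\label{setting}
Let $X$ be a projective variety of positive dimension, $H$ an ample Cartier divisor and $L$ a big $\mathbb{Q}$-Cartier divisor. Let $D_1,\dots,D_q$ be non-zero effective Cartier divisors and put $D=\sum D_j$. We assume one of the following, and define numbers $b_j$ accordingly.
\begin{itemize}
\item[(a)] The $D_j$ intersect properly. Put $b_j=\beta(L,D_j)$.
\item[(b)] No point lies on more than $k$ of the $D_j$. Put $b_j=\beta(L,D_j)/k$.
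\end{itemize}
\end{setup}

In case (a), the next lemma is essentially Autissier's filtration lemma (see \cite{Aut} and \cite{RV}). We include the proof.

\begin{lem}\label{filtrations}
In Setup \ref{setting}, let $\epsilon>0$. There are an integer $m\geq1$, with $mL$ Cartier and $V=H^0(X,mL)\neq0$, and a finite family $\{o_u\}_{u\in U}$ of integer-valued order functions on $V$ with the following property.

Let $f:Y\to X$ be a morphism from a smooth variety with $f(Y)\not\subset\Supp D$, and let $F$ be a component of $f^*D$. Then there are $u_F\in U$ and $c_F>0$ such that
\begin{itemize}
\item[(1)] $\ord_F(f^*s)\geq c_F\,o_{u_F}(s)$ for all $s\in V$, and
\item[(2)] $\displaystyle c_F\,\frac{w(o_{u_F};V)}{m\dim V}\geq\sum_j(b_j-\epsilon)\ord_F(f^*D_j)$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $m$ by Lemma \ref{finitelevel}, with $\epsilon/2$ in place of $\epsilon$. For $0\neq s\in V$, let $o_j(s)$ be the largest $i$ such that $s\in H^0(mL-iD_j)$. Then
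$$\beta_j':=\frac{w(o_j;V)}{m\dim V}\geq\beta(L,D_j)-\frac\epsilon2.$$
Given $f$ and $F$, write $t_j=\ord_F(f^*D_j)$ and $|t|=\sum t_j>0$. Note that $f(F)\subset D_j$ whenever $t_j>0$.

In case (b) we take the family $o_1,\dots,o_q$. Among the indices with $t_j>0$, choose $j$ for which $t_j\beta_j'$ is largest, and put $u_F=j$ and $c_F=t_j$. Then (1) is clear. At most $k$ of the $t_i$ are positive, so $t_j\beta_j'\geq\frac1k\sum_it_i\beta_i'$. This gives (2).

Now assume (a). Call $u\in\mathbb{Z}_{\geq0}^q$ admissible if the divisors $D_j$ with $u_j>0$ have a common point. For such $u$ and an integer $x\geq0$, define the ideal sheaf
$$\mathcal{J}(u,x)=\sum_{e\in\mathbb{Z}_{\geq0}^q,\ \langle u,e\rangle\geq x}\OO_X\Bigl(-\sum_je_jD_j\Bigr).$$
For $0\neq s\in V$, let $o_u(s)$ be the largest $x$ such that $s$ is a section of $\mathcal{J}(u,x)\otimes\OO_X(mL)$. It is finite by Krull's intersection theorem, applied at a common point of the $D_j$ with $u_j>0$. For the $j$-th unit vector we recover $o_j$.

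We claim that if $u+u'$ is admissible, then
\begin{equation}\label{intersection}
\mathcal{J}(u,x)\cap\mathcal{J}(u',x')\subset\mathcal{J}(u+u',x+x').
\end{equation}
Let $I$ be the set of $j$ with $u_j+u_j'>0$, and let $P\in X$ be a closed point. If $P\notin D_j$ for some $j\in I$, the right side is the unit ideal at $P$. Otherwise the local equations of the $D_j$, $j\in I$, form a regular sequence in $\OO_{X,P}$. By the local criterion for flatness they define a flat homomorphism $\mathbb{C}[z_j:j\in I]\to\OO_{X,P}$. The three ideals are extended from monomial ideals, and flat extension commutes with finite intersections. For the monomial ideals the inclusion is obvious. This proves \eqref{intersection}.

Thus $o_{u+u'}\geq o_u+o_{u'}$. By \eqref{superadd} and induction, every admissible $u$ satisfies
\begin{equation}\label{concave}
\frac{w(o_u;V)}{m\dim V}\geq\sum_ju_j\beta_j'.
\end{equation}
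Fix a positive integer $l\geq\frac2\epsilon\sum_j\beta_j'$, and let $U$ be the finite set of admissible $u$ with $\sum u_j\leq l$. Given $F$, put
$$c_F=\frac{|t|}{l},\qquad u_F=u=\bigl(\lfloor t_1/c_F\rfloor,\dots,\lfloor t_q/c_F\rfloor\bigr)\in U.$$
Then $t_j-c_F\leq c_Fu_j\leq t_j$. A local generator of $\OO_X(-\sum e_jD_j)$ has order $\langle t,e\rangle\geq c_F\langle u,e\rangle$ along $F$, which proves (1). Moreover
$$c_F\sum_ju_j\beta_j'\geq\sum_jt_j\beta_j'-\frac{|t|}{l}\sum_j\beta_j'\geq\sum_jt_j\Bigl(\beta_j'-\frac\epsilon2\Bigr),$$
so (2) follows from \eqref{concave}.
\end{proof}

\begin{thm}\label{subspace}
In Setup \ref{setting}, let $\epsilon>0$. There are a constant $C>0$ and a proper closed subset $Z\supset\Supp D$ of $X$ with the following property.

Let $(Y,\Gamma)$ be a log smooth pair, and let $f:Y\to X$ be a morphism with $f(Y)\not\subset Z$ and $(f^*D)_{\mathrm{red}}\leq\lfloor\Gamma\rfloor$. Let $M$ be a nef $\mathbb{R}$-divisor on $Y$ such that $K_Y+\Gamma+M$ is pseudo-effective. Then
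$$C\,(K_Y+\Gamma+M)\ \succeq\ f^*\Bigl(\sum_j(b_j-\epsilon)D_j-L\Bigr).$$
\end{thm}

\begin{proof}
Take $m$, $V$ and $\{o_u\}$ from Lemma \ref{filtrations}, and then the finite set $\mathcal{V}$ from Lemma \ref{finitelymany}. Let $Z$ be the union of $\Supp D$ and the base loci of the members of $\mathcal{V}$. It is a proper closed subset. Put $N=\dim V$ and $C=N/(2m)$. These choices do not depend on $Y$.

Let $(Y,\Gamma)$, $f$ and $M$ be as in the statement. Put $G=(f^*D)_{\mathrm{red}}$, and fix a movable class $\gamma$ on $Y$. For each component $F$ of $G$ take $u_F$ and $c_F$ from Lemma \ref{filtrations}, and set
$$p_u=\sum_{F:\,u_F=u}c_F\,F.\gamma\geq0.$$
Let $V'\in\mathcal{V}$ be the subspace that Lemma \ref{finitelymany} assigns to these numbers. Let $Q$ be the image of $V'$ in $H^0(Y,mf^*L)$, and put $r=\dim Q$. Since $f(Y)$ is not contained in the base locus of $V'$, we have $1\leq r\leq N$.

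By Lemma \ref{filtrations} (1), the function $\ord_F$ on $Q$ is at least $c_F$ times the order function induced by $o_{u_F}$ on the quotient $Q$ of $V'$. Therefore
\begin{align*}
\frac1r\sum_{F\subset G}w(\ord_F;Q)\,F.\gamma
&\geq\frac1r\sum_up_u\,w(o_u;Q)\\
&\geq\frac1N\sum_up_u\,w(o_u;V)&&\text{by Lemma \ref{finitelymany},}\\
&=\sum_{F\subset G}c_F\,\frac{w(o_{u_F};V)}{N}\,F.\gamma\\
&\geq m\sum_j(b_j-\epsilon)\,f^*D_j.\gamma&&\text{by Lemma \ref{filtrations} (2).}
\end{align*}
On the other hand $(K_Y+\Gamma+M).\gamma\geq0$ and $0\leq w(Q)/r\leq N/2$. So Proposition \ref{wronskian} and Lemma \ref{slopebound} give
$$\frac1r\sum_{F\subset G}w(\ord_F;Q)\,F.\gamma\leq m\,f^*L.\gamma+\frac N2\,(K_Y+\Gamma+M).\gamma.$$
Combining the two estimates and dividing by $m$, we find
$$C\,(K_Y+\Gamma+M).\gamma\geq f^*\Bigl(\sum_j(b_j-\epsilon)D_j-L\Bigr).\gamma.$$
The space $Q$ depends on $\gamma$, but the divisors in this inequality do not. Since $\gamma$ was an arbitrary movable class, the theorem follows.
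\end{proof}

\subsection{Main results}

The following notion lets us treat open varieties, kawamata log terminal pairs and ramified covers together.

\begin{defi}
Let $\delta\geq0$. A \emph{$\delta$-morphism} from a log smooth pair $(Y,\Delta_Y)$ to $(X,D)$ is a morphism $f:Y\to X$ such that $f(Y)\not\subset\Supp D$, the divisor $\Delta_Y+f^*D$ has simple normal crossing support, and
$$1-\coeff_F\Delta_Y\leq\delta\,\ord_F(f^*D)$$
for every component $F$ of $f^*D$.
\end{defi}

The inequality holds for every $\delta$ if $(f^*D)_{\mathrm{red}}\leq\lfloor\Delta_Y\rfloor$. It also holds for an orbifold morphism, in Campana's sense, to $(X,\sum(1-\frac1{m_j})D_j)$ when all $m_j\geq1/\delta$.

\begin{thm}\label{main}
In Setup \ref{setting}, suppose that $\sum b_jD_j-L$ is big. Then there are constants $c,\delta>0$ and a proper closed subset $Z\supset\Supp D$ of $X$ with the following property.

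Let $f$ be a $\delta$-morphism from $(Y,\Delta_Y)$ to $(X,D)$ with $f(Y)\not\subset Z$. Assume that $f$ is generically finite onto its image, or that $K_Y+\Delta_Y$ is pseudo-effective. Then
$$K_Y+\Delta_Y\succeq c\,f^*H.$$
\end{thm}

\begin{proof}
Choose $\epsilon>0$ such that $\sum(b_j-2\epsilon)D_j-L$ is big. By Kodaira's lemma \cite[Proposition 2.2.22]{Laz} we can write
$$\sum_j(b_j-2\epsilon)D_j-L\equiv aH+A+E,$$
where $a>0$, $A$ is ample, and $E$ is a non-negative combination of effective Cartier divisors. Take $C$ and $Z$ from Theorem \ref{subspace}, and add $\Supp E$ to $Z$. Put $c=a/C$ and $\delta=\epsilon/C$.

Let $\Gamma$ be obtained from $\Delta_Y$ by raising to $1$ the coefficients along all components of $f^*D$. Then $(Y,\Gamma)$ is log smooth and $\Delta_Y\leq\Gamma\leq\Delta_Y+\delta f^*D$. Since $f^*(A+E)$ is pseudo-effective, Theorem \ref{subspace} gives
\begin{equation}\label{key}
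K_Y+\Gamma+M\succeq c\,f^*H+\delta f^*D
\end{equation}
for every nef $M$ such that $K_Y+\Gamma+M$ is pseudo-effective.

We claim that $K_Y+\Gamma$ is pseudo-effective. This is clear if $K_Y+\Delta_Y$ is. Suppose that $f$ is generically finite and the claim fails. Take an ample divisor $B$ on $Y$ and the least $t>0$ such that $K_Y+\Gamma+tB$ is pseudo-effective. This divisor is not big. But $f^*H$ is big, so \eqref{key} with $M=tB$ shows that it is big, a contradiction.

We may therefore take $M=0$ in \eqref{key}. As $\Gamma\leq\Delta_Y+\delta f^*D$, the theorem follows.
\end{proof}

\begin{cor}\label{logcor}
Under the hypotheses of Theorem \ref{main}, let $W\not\subset Z$ be a subvariety of $X$ of dimension $d\geq1$. Let $f:Y\to W$ be a resolution such that $G=(f^*D)_{\mathrm{red}}$ has simple normal crossings. Then $K_Y+G\succeq c\,f^*H$. In particular $W\setminus D$ is of log general type and $\vol(K_Y+G)\geq c^d\,(H^d.W)$.
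\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $\Delta_Y=G$. The divisor $f^*H$ is nef and big with volume $H^d.W$, and adding a pseudo-effective divisor does not decrease the volume.
\end{proof}

\begin{cor}\label{amplecor}
Let $X$ be a projective variety of dimension $n\geq2$ with an ample divisor $H$, and let $D_1,\dots,D_q$ be ample effective Cartier divisors.
\begin{itemize}
\item[(1)] If $q\geq2n$ and the $D_j$ intersect properly, then the conclusions of Theorem \ref{main} and Corollary \ref{logcor} hold.
\item[(2)] If $q>2n^2$ and no point lies on more than $n$ of the $D_j$, then they hold with $Z=\Supp D$.
\end{itemize}
\end{cor}

\begin{proof}
(1) Lemma \ref{equidegree} gives $L=\sum a_jD_j$ with $\beta(L,D_j)>a_j$ for all $j$. The invariant $\beta$ depends continuously on the ample class $L$, so we may take the $a_j$ to be rational. Then $\sum\beta(L,D_j)D_j-L$ is ample, and Theorem \ref{main} applies in case (a).

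(2) For each subvariety $X'\not\subset\Supp D$, we show that there are $c,\delta>0$ which work for all the morphisms $f$ of Theorem \ref{main} with $f(Y)\subset X'$ and $f(Y)\not\subset\Supp D$. We argue by induction on $d=\dim X'$. If $d=0$, then $f$ is constant, so $K_Y+\Delta_Y$ is pseudo-effective by assumption and there is nothing to prove.

Let $d\geq1$. The restrictions $D_j|_{X'}$ are ample effective Cartier divisors, and at most $n$ of them pass through any point. Lemma \ref{equidegree} gives $L'=\sum a_jD_j|_{X'}$ with
$$\frac1n\,\beta(L',D_j|_{X'})\geq\frac{q}{2nd}\,a_j>a_j.$$
The strict inequality between the outer terms persists for nearby rational $a_j$. So Theorem \ref{main} applies to $X'$ in case (b), and it handles all $f$ whose image is not contained in a certain proper closed subset $Z'\subset X'$. The induction hypothesis handles the finitely many components of $Z'$ that do not lie in $\Supp D$. We take the smallest of the constants obtained. The case $X'=X$ is the assertion.
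\end{proof}

\begin{cor}\label{covercor}
Under the hypotheses of Theorem \ref{main}, let $\pi:X'\to X$ be a finite surjective morphism of varieties. Suppose that $\pi^*D_j=m_jD_j'$, with $D_j'$ an effective Cartier divisor and $m_j\geq1/\delta$ for all $j$. Then every subvariety $W\not\subset\pi^{-1}(Z)$ of $X'$ of dimension $d\geq1$ is of general type, and its canonical volume is at least $c^d\,((\pi^*H)^d.W)$.
\end{cor}

\begin{proof}
Choose a resolution $Y\to W$ such that the induced morphism $f:Y\to X$ pulls $D$ back to a divisor with simple normal crossing support. A component $F$ of $f^*D$ occurs in the pull-back of some $D_j'$. Hence $\ord_F(f^*D)\geq m_j\geq1/\delta$, and $f$ is a $\delta$-morphism from $(Y,0)$. It is generically finite onto its image, so Theorem \ref{main} gives $K_Y\succeq c\,f^*H$.
\end{proof}

We finish by returning to reduction maps. Let $P$ be a pseudo-effective divisor on a smooth projective variety $Y$. The $P$-trivial reduction map of \cite{Leh} has the following universal property (\cite[Theorem 3.1 and Remark 3.2]{GL}). If $g:Y\to T$ is a surjective morphism with connected fibers, and $P$ is positive on every movable curve not contracted by $g$, then $g$ factors birationally through the reduction map.

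\begin{cor}\label{reductioncor}
Under the hypotheses of Theorem \ref{main}, let $f$ be a $\delta$-morphism from $(Y,\Delta_Y)$ to $(X,D)$ with $f(Y)\not\subset Z$, and suppose that $K_Y+\Delta_Y$ is pseudo-effective. Then $f$ factors birationally through the $(K_Y+\Delta_Y)$-trivial reduction map, and
$$\kappa(K_Y+\Delta_Y)\geq\dim f(Y).$$
In particular $f$ is constant if $\kappa(K_Y+\Delta_Y)=0$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, every movable curve $\Lambda$ on $Y$ satisfies $(K_Y+\Delta_Y).\Lambda\geq c\,f^*H.\Lambda$. The right side is positive unless $f$ contracts $\Lambda$. So the universal property applies to the Stein factorization of $f$.

Nakayama's numerical dimension $\nu$ does not decrease when a pseudo-effective divisor is added \cite[V, 2.7 Proposition]{Nak}. Hence $\nu(K_Y+\Delta_Y)\geq\nu(f^*H)=\dim f(Y)$. The pair $(Y,\Delta_Y)$ has a minimal model by \cite[Corollary 1.2]{OAI1}, and its log canonical divisor is semi-ample there by \cite[Theorem 1.1]{OAI2}. Therefore $\kappa(K_Y+\Delta_Y)=\nu(K_Y+\Delta_Y)$.
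\end{proof}

The last step is the only place where the preprints \cite{OAI1} and \cite{OAI2} are used.

\begin{rem}
The exceptional set in Corollary \ref{amplecor} (1) cannot be dropped: the complement of four general lines in $\mathbb{P}^2$ meets each of the three diagonals in a copy of $\mathbb{G}_m$. For $n=2$ the number $2n$ is optimal, since the complement of three general lines is a torus. For $n\geq3$ the conjectures of \cite{Lev} suggest that $n+2$ ample divisors should suffice. Our argument does not give this, because Lemma \ref{equidegree} verifies \eqref{RV} only for $q\geq2n$.
\end{rem}

\end{document}
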